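\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem*{MainThm}{Main Theorem}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\init}{\operatorname{in}}
\newcommand{\rect}{\mathtt{rectification}}
\newcommand{\short}{\mathtt{shortroots}}

\begin{document}
\title{A counting rule for Levi-movable Schubert calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thomas and Yong expressed each Schubert intersection number of a cominuscule flag variety as a short root factor times the number of tableaux with a given rectification. We prove a rule of the same form, with the same factor, for all Levi-movable intersection numbers of every $G/P$, that is, for the whole Belkale--Kumar product. Rectification becomes a piecewise-linear map, and the statement and proof are root system uniform. We also show that these numbers lie in $\#\mathrm P$ in all Lie types. Both results rest on a transversality theorem for an explicit open set of triples of flags.
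\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper extends the rule of Thomas and Yong \cite{TY} from (co)minuscule flag varieties to the Levi-movable Schubert calculus of an arbitrary $G/P$.

Let $G$ be a simply connected simple complex group, with opposite Borel subgroups $B,B_-$, their unipotent radicals $U_+,U_-$, torus $H=B\cap B_-$ and Weyl group $W$. Let $\Phi^+$ be the positive roots and $N=|\Phi^+|$. Let $P=LU\supseteq B$ be \emph{any} parabolic subgroup, with Levi subgroup $L\supseteq H$. Write $\Lambda$ for the set of roots of $U$, and call its elements {\bf boxes}. The {\bf level} of a box is the sum of its coefficients on the simple roots outside $L$. The boxes of level $j$ form $\Lambda_j$.

A {\bf shape} is the inversion set $\lambda=\{\alpha\in\Phi^+:w\alpha<0\}\subseteq\Lambda$ of a minimal length representative $w=w_\lambda$ of a coset in $W/W_P$. It indexes the class $\sigma_\lambda$ of $\overline{B_-w_\lambda P/P}$. The {\bf Schubert intersection numbers} are given by
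\[\sigma_\lambda\cdot\sigma_\mu=\sum_\nu c_{\lambda,\mu}^\nu(G/P)\,\sigma_\nu .\]
Call $(\lambda,\mu,\nu)$ {\bf balanced} if
\[|\lambda\cap\Lambda_j|+|\mu\cap\Lambda_j|=|\nu\cap\Lambda_j|\qquad\text{for every }j.\]
The balanced triples with $c_{\lambda,\mu}^\nu\ne0$ are the {\bf Levi-movable} triples of Belkale and Kumar \cite{BK}. Keeping only the balanced terms defines their product on $H^\star(G/P)$, which governs the eigenvalue problem for $G$. If $G/P$ is cominuscule then there is only one level, and this product is the cup product.

In the cominuscule case, \cite{TY} computes $c_{\lambda,\mu}^\nu$ by counting standard tableaux of shape $\nu/\lambda$ with a fixed rectification. Chaput and Perrin \cite{CP} extended that rule to the $\Lambda$-(co)minuscule classes of Kac--Moody flag varieties. In finite type these are, up to Langlands duality, the shapes that lie in level one. The Belkale--Kumar product was computed in type $A$ by Knutson and Purbhoo \cite{KP}, and for $P=B$ by Francone and Ressayre \cite{FR}. Ressayre \cite{Re} characterized its coefficients equal to $1$ in types $A$, $B$ and $C$.

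There has been much recent progress on arbitrary triples. In type $A$, Lam \cite{Lam} gave a counting rule, and Hodges and Yin \cite{HY} gave one that proves membership in $\#\mathrm P$. Spink and Tewari \cite{ST} extracted from Kostant's harmonic forms, which exist in every type, a sum of squares with rational weights. To our knowledge, membership in $\#\mathrm P$ was not known for the Belkale--Kumar product in types $B$, $C$ and $D$, even on isotropic Grassmannians.

We treat all balanced triples, for all $G$ and $P$. We do not obtain a rule for unbalanced triples; see Section~\ref{sec:final}.

\subsection{Statement of the main result}\label{sec:statement}
Fix a Chevalley basis $\{e_\beta\}$. Put $x_{\pm i}(t)=\exp(te_{\pm\alpha_i})$ and $\dot s_i=x_i(-1)x_{-i}(1)x_i(-1)$, and define $\dot w$ by reduced words. Fix a reduced word $s_{i_1}\cdots s_{i_N}$ for the longest element $w_0$. It lists $\Phi^+$ as $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. The flags opposite to $B$ are, each exactly once,
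\[F(p)=x_{i_1}(p_1)\dot s_{i_1}\cdots x_{i_N}(p_N)\dot s_{i_N}B,\qquad p\in\CC^N .\]
Let $k^+$ be the position of the next occurrence of the letter $i_k$. A filling $T=(T_1,\dots,T_N)$ of $\Phi^+$ by real numbers is {\bf convex} if
\begin{equation}\label{eq:convex}
T_k+T_{k^+}>\sum_{k<l<k^+}|\langle\alpha_{i_k},\alpha_{i_l}^\vee\rangle|\,T_l\qquad\text{whenever $k^+$ exists.}
\end{equation}
For instance, use the word that alternates between the two color classes of the Dynkin diagram, and let $T_k$ be the coefficient of $\alpha_{i_k}^\vee$ in $2\rho^\vee$. Then the two sides of (\ref{eq:convex}) differ by at least $2$. Call this the {\bf basic filling}.

For $z\in W$ with a chosen reduced word $s_{j_1}\cdots s_{j_m}$, put
\[Y_z=x_{-j_1}(q_1)\cdots x_{-j_m}(q_m).\]
If $\lambda\subseteq\nu$ are shapes, the root subgroups of the {\bf skew shape} $\nu/\lambda=\nu\setminus\lambda$ form a group $U_{\nu/\lambda}\subseteq U$. Here $z=w_\lambda w_\nu^{-1}$ has length $|\nu/\lambda|$, so $Y_z$ has one variable for each box. Define $y_{\nu/\lambda}\in U_{\nu/\lambda}$ by
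\begin{equation}\label{eq:y}
\dot w_\lambda\,y_{\nu/\lambda}\,\dot w_\nu^{-1}B=Y_zB .
\end{equation}

Let $u_0$ be the longest element of $W_P$, and let $\lambda^\vee=\Lambda\setminus u_0\lambda$ be the Poincar\'e dual shape. Given a balanced triple, put $(\lambda_1,\lambda_2,\lambda_3)=(\lambda,\nu^\vee,\mu)$ and $\theta_i=\lambda_{i+1}^\vee/\lambda_i$ for $i=1,2,3$, reading the indices of $\lambda_i$ modulo $3$. Thus
\[\theta_1=\nu/\lambda,\qquad \theta_2=\mu^\vee/\nu^\vee,\qquad\theta_3=\lambda^\vee/\mu .\]
Together with $\theta_0=\Phi^+\setminus\Lambda$, these sets have $N$ elements in all. Give them independent variables $q=(q_1,\dots,q_N)$. A {\bf skew filling} $S\in\RR^N$ assigns a real number to each of them. Let $\deg_S$ be the degree function on $\CC(q)$ that takes a Laurent polynomial to the largest value of $\sum m_jS_j$ over its monomials $q^m$.

Put $y_i=y_{\theta_i}$ and $B_L^-=L\cap B_-$, and form $Y_{u_0}$ from the variables of $\theta_0$. Consider the {\bf triangle equation}
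\begin{equation}\label{eq:triangle}
(y_1\dot u_0k_2)(y_2\dot u_0k_3)(y_3\dot u_0k_1)=1
\end{equation}
in unknowns $k_i\in B_L^-U_{\lambda_i}$, where $k_1\in Y_{u_0}U_{\lambda_1}$ and $k_2$ is unipotent. It is solved by Gaussian elimination, one level at a time, and it has at most one solution over $\CC(q)$ (Lemma~\ref{lem:solve}). Define rational functions $p_k(q)$ by
\begin{equation}\label{eq:p}
F(p)=Y_{w_\lambda w_\nu^{-1}}^{-1}\;\dot w_\lambda\,(y_3\dot u_0k_1)^{-1}\,\dot w_\mu^{-1}\dot w_0B,
\end{equation}
where the first factor uses the variables of $\theta_1$. Finally, set
\[\rect(S)=(\deg_Sp_1,\dots,\deg_Sp_N).\]
This is a continuous piecewise-linear map with integer coefficients. If some $\lambda_i\not\subseteq\lambda_{i+1}^\vee$, or if (\ref{eq:triangle}) has no solution, we agree that no filling rectifies.

Let $d\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots. Let $\short(\lambda)$ count the short roots in $\lambda$, and put
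\[\kappa=d^{\,\short(\nu)-\short(\lambda)-\short(\mu)}.\]

\begin{MainThm}
Let $(\lambda,\mu,\nu)$ be a balanced triple for any $G/P$, and fix any convex filling $T$. Then
\[c_{\lambda,\mu}^\nu(G/P)=\kappa\cdot\#\{S:\rect(S)=T\}.\]
Without the factor $\kappa$, the count is the corresponding intersection number of the Langlands dual flag variety.
\end{MainThm}

Minuscule flag varieties are dual to cominuscule ones. So the two sentences extend the cominuscule and minuscule halves of the theorem of \cite{TY}. If the entries of $T$ are integer multiples of $\kappa$, then all the fillings counted are integral.

\begin{Theorem}\label{thm:sharpP}
The structure constants of the Belkale--Kumar product lie in $\#\mathrm P$. The input is the Dynkin diagram of $G$, the nodes of $P$, and reduced words for $w_\lambda,w_\mu,w_\nu$.
\end{Theorem}

The idea of sorting intersection points by the valuations of parameters like $q$, with a determinant as ramification index, is due to Hodges and Yin \cite{HY}. Convexity plays the role of their Monge inequalities. Their argument uses an incidence equation that is linear in matrix entries, which is special to type $A$. Our two new ingredients are Theorem~\ref{thm:transverse}, which makes every balanced problem transverse on an explicit open set, and the identity of volume forms in Proposition~\ref{prop:volume}, which produces $\kappa$.

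Section~2 has preliminaries and Section~3 has examples. Transversality is proved in Section~4, the Main Theorem in Section~5, and Theorem~\ref{thm:sharpP} in Section~6.

\section{Flag varieties and their coordinates}

Throughout, $c=c_{\lambda,\mu}^\nu(G/P)$ is the degree of $\sigma_{\lambda_1}\sigma_{\lambda_2}\sigma_{\lambda_3}$. Groups, cells and flag varieties carry their Chevalley $\ZZ$-forms.

\subsection{Cells and conormal spaces}
The flag $F_\lambda=w_\lambda^{-1}w_0B$ has stabilizer $B_\lambda=w_\lambda^{-1}B_-w_\lambda$, and $P\cap B_\lambda=B_L^-U_\lambda$. For $F=gF_\lambda$, let $C_\lambda(F)=gB_\lambda P/P$ be the Schubert cell and $X_\lambda(F)$ its closure. Thus $eP\in C_\lambda(F)$ exactly when $F=gF_\lambda$ with $g\in P$. Identify the cotangent space at $eP$ with $\fu=\operatorname{Lie}U$ by the invariant form. The conormal space of this cell at $eP$ is then
\[\fu\cap\operatorname{Lie}\operatorname{Stab}(F)=\Ad(g)\fu_\lambda .\]
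For $g_1,g_2,g_3\in P$ consider
\begin{equation}\label{eq:conormal}
\fu_{\lambda_1}\oplus\fu_{\lambda_2}\oplus\fu_{\lambda_3}\longrightarrow\fu,\qquad(\xi_i)\longmapsto\sum_i\Ad(g_i)\xi_i .
\end{equation}
When $|\lambda|+|\mu|=|\nu|$, we have $c\neq0$ if and only if (\ref{eq:conormal}) is bijective for general $g_i\in P$ \cite{BK}. By definition, the triple is Levi-movable if it is bijective for general $g_i\in L$.

\begin{Lemma}\label{lem:movable}
A triple is Levi-movable if and only if it is balanced and $c\ne0$. In that case $\lambda_i\subseteq\lambda_{i+1}^\vee$ for all $i$.
\end{Lemma}
\begin{proof}
Since $L$ preserves levels, Levi-movable triples are balanced. For a balanced triple, (\ref{eq:conormal}) is block triangular with one square block for each level. These blocks depend only on the Levi parts of the $g_i$, which gives the converse. For general $g_i\in L$ we have $g_i^{-1}g_{i+1}\in B_L^-\dot u_0B_L^-$, and $B_L^-$ preserves each $\fu_{\lambda_i}$. So injectivity forces $\lambda_i\cap u_0\lambda_{i+1}=\emptyset$.
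\end{proof}

\subsection{Charts}
For $q\ne0$ we have $x_{-j}(q)\in x_j(1/q)\dot s_j\alpha_j^\vee(q)U_+$. Therefore
\[Y_zB=x_{j_1}(a_1)\dot s_{j_1}\cdots x_{j_m}(a_m)\dot s_{j_m}B,\]
where $a_k=\pm m_k/q_k+r_k$ for a monomial $m_k$ and an integer Laurent polynomial $r_k$ in $q_1,\dots,q_{k-1}$. Hence $q\mapsto Y_zB$ is an open immersion of a torus into $BzB/B$, over $\ZZ$. This is Lusztig's parametrization; see \cite{MR}.

If $\lambda\subseteq\nu$ and $z=w_\lambda w_\nu^{-1}$, then $w_\lambda$ carries $\nu/\lambda$ to $\{\alpha>0:z^{-1}\alpha<0\}$. So (\ref{eq:y}) defines an open immersion of a torus into $U_{\nu/\lambda}$. Since $Y_z\in U_-$,
\begin{equation}\label{eq:opposite}
\text{the flags $F_\lambda$ and $y_{\nu/\lambda}\,w_\nu^{-1}B=y_{\nu/\lambda}\,\dot u_0F_{\nu^\vee}$ are opposite.}
\end{equation}
Here we used $w_{\nu^\vee}=w_0w_\nu u_0$.

\subsection{The triangle equation}
Let the triple be balanced, with $\lambda_i\subseteq\lambda_{i+1}^\vee$. Write $k_i=\bar k_in_i$, where $\bar k_i\in B_L^-$ and $n_i\in U_{\lambda_i}$. The Levi part of (\ref{eq:triangle}) reads
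\[(\dot u_0\bar k_2\dot u_0^{-1})(\dot u_0^2\bar k_3)=Y_{u_0}^{-1}\dot u_0^{-1}.\]
This is a Gaussian decomposition in $L$. It exists uniquely over the ring of integer Laurent polynomials, because $Y_{u_0}\in Bu_0B$. So the $\bar k_i$ are known. Put
\[g_1=1,\qquad g_2=y_1\dot u_0k_2,\qquad g_3=g_2y_2\dot u_0k_3 .\]
Let $D$ be the determinant of (\ref{eq:conormal}) for these $g_i$, in the bases $\{e_\beta\}$. It depends only on the Levi parts, so it is a Laurent polynomial in the variables of $\theta_0$.

Let $\cZ$ be the $\ZZ$-scheme of solutions of (\ref{eq:triangle}) in which the variables of $\theta_0$ range over a torus $\TT_0$ and each $y_i$ ranges over all of $U_{\theta_i}$. Let $\cZ^\circ\subseteq\cZ$ be the open subscheme where each $y_i$ lies in its torus. The variables $q$ give a map $\pi:\cZ^\circ\to\TT=\mathbb G_m^N$.

We use twice the following fact. Given an exact sequence $0\to E\to V\oplus V'\to E'\to0$ of trivialized vector bundles, with $E$ and $V$ of equal rank,
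\begin{equation}\label{eq:det}
\det(E\to V)=(\text{unit})\cdot\det(V'\to E').
\end{equation}

\begin{Lemma}\label{lem:solve}
\begin{itemize}
\item[(a)] For each $i$ modulo $3$, the data $(y_{i-1},n_i,y_i)$ and the point of $\TT_0$ identify $\cZ$ with the product of an affine space and $\TT_0$.
\item[(b)] Every unit on $\cZ^\circ$ has the form $\pm q^m$.
\item[(c)] The Jacobian of $\pi$ is $D$ times a unit.
\item[(d)] Equation (\ref{eq:triangle}) has exactly one solution over $\CC(q)$ if $D\neq0$, and none if $D=0$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) The equation is cyclic, so take $i=1$. The sets $\lambda_2$, $\theta_2$, $u_0\lambda_3$ partition $\Lambda$. Thus multiplication $U_{\lambda_2}\times U_{\theta_2}\times U_{u_0\lambda_3}\to U$ is an isomorphism. It follows that $k_2y_2\dot u_0k_3$ runs exactly once over the elements of $P$ with the prescribed Levi part. So (\ref{eq:triangle}) determines $(n_2,y_2,n_3)$ from the other data, which are free.

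(b) By (a), the coordinate ring of $\cZ$ is factorial, and its units are signed monomials. Also each map $\cZ\to U_{\theta_i}$ is the projection to a factor. Hence a prime divisor of $\cZ$ that misses $\cZ^\circ$ is cut out by a prime of some $\ZZ[U_{\theta_i}]$ that is invertible on the torus. Such a function is a signed monomial.

(c) The left side of (\ref{eq:triangle}) defines a map $\TT\times\prod U_{\lambda_i}\to U$, which is smooth by the proof of (a). Its fiber over $1$ is $\cZ^\circ$. On that fiber, replacing $k_i$ by $k_i\exp\xi_i$ changes the product from $1$ to $g_i(\exp\xi_i)g_i^{-1}$. So the derivative along $\prod U_{\lambda_i}$ is (\ref{eq:conormal}). Apply (\ref{eq:det}).

(d) Suppose the equation has been solved in levels below $j$. In level $j$ it is then an inhomogeneous linear equation for the level $j$ coordinates of the $n_i$. Its matrix is the $j$th diagonal block of (\ref{eq:conormal}). This settles the case $D\ne0$. If $D=0$, then $\pi$ is not dominant over $\CC$, by (a) and (c).
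\end{proof}

\subsection{The big cell}
Let $v_\rho$ be a highest weight vector of the module $V_\rho$. Let $\Delta(p)$ be the coefficient of $v_\rho$ in $x_{i_1}(p_1)\dot s_{i_1}\cdots x_{i_N}(p_N)\dot s_{i_N}v_\rho$. Then $F(p)$ is opposite to $w_0B$ if and only if $\Delta(p)\ne0$. Whenever $k^+$ exists, put
\[X_k=\frac1{p_kp_{k^+}}\prod_{k<l<k^+}p_l^{-\langle\alpha_{i_k},\alpha_{i_l}^\vee\rangle}.\]
Thus $T$ is convex exactly when every $\deg_TX_k<0$.

Let $z_i=p_k$, where $k$ is the first occurrence of the letter $i$. By triangularity, the $X_k$ and $z_i$ form a basis of the group of Laurent monomials in $p$. The torus $H$ scales $p_k$ by $\beta_k$. The weights of the $z_i$ form a basis of the root lattice, again by triangularity. Each $X_k$ is $H$-invariant, since telescoping $s_{i_1}\cdots s_{i_l}\alpha_{i_k}$ over $k\le l<k^+$ gives
\[\beta_k+\beta_{k^+}=-\sum_{k<l<k^+}\langle\alpha_{i_k},\alpha_{i_l}^\vee\rangle\beta_l .\]

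The next lemma is essentially known. The leading term $p_1\cdots p_N$ appears in \cite{Kn}, and the expansion is in the spirit of the trails of \cite{BZ}.

\begin{Lemma}\label{lem:Delta}
\begin{itemize}
\item[(a)] $\Delta=\pm p_1\cdots p_N\,(1+R(X))$, where $R$ is a polynomial with $R(0)=0$.
\item[(b)] $\Delta$ has degree at most $N^2$, and the absolute values of its coefficients sum to at most $2^{2N^4}$.
\item[(c)] There are polynomials $A_1,\dots,A_N$ with $dp_1\wedge\dots\wedge dp_N/\Delta=\pm\bigwedge_kd\log A_k$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) A monomial $p^m$ of $\Delta$ comes from a sequence of weights of $V_\rho$ with $\gamma_N=\gamma_0=\rho$ and $\gamma_{k-1}=s_{i_k}\gamma_k+m_k\alpha_{i_k}$. The coefficient of $\alpha_{i_k}$ in $\rho-\gamma_l$ has a constant value $b_k\ge0$ for $k\le l<k^+$. It vanishes before the first occurrence of $i_k$, and from the last occurrence on. Let $k^-$ be the previous occurrence, with $b_{k^-}=0$ if there is none. Then
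\[m_k=1-b_k-b_{k^-}-\sum_{l<k<l^+}\langle\alpha_{i_l},\alpha_{i_k}^\vee\rangle b_l ,\]
that is, $p^m=p_1\cdots p_N\prod X_k^{b_k}$. The constant sequence contributes $\pm p_1\cdots p_N$.

(b) Roots and coroots have height at most $N$. Since $\Delta$ has weight $\sum\beta_k$, it has degree at most $N^2$, and so at most $2^{N^3}$ monomials. For $|t|\le1$, the operator $x_i(t)$ has norm at most $2^N$ in the unitary structure of $V_\rho$. Hence $|\Delta|\le2^{N^2}$ on the unit torus, and each coefficient obeys the same bound.

(c) Let $A_k$ be the coefficient of $v_{\omega_{i_k}}$ in its image under the product of the first $k$ factors. Then $A_k=\pm p_kA_{k^-}+(\text{a polynomial in }p_1,\dots,p_{k-1})$, with $A_{k^-}=1$ if $k^-$ does not exist. Also $\Delta$ is the product of the $A_k$ over the last occurrences $k$. The formula follows.
\end{proof}

\section{Examples of the rule}

\noindent\emph{Complete flags in $\CC^3$.}
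Use the word $s_1s_2s_1$, so that $T$ is convex when $T_1+T_3>T_2$. Take $\lambda=\{\alpha_1\}$, $\mu=\{\alpha_2,\alpha_1+\alpha_2\}$ and $\nu=\Phi^+$. Then $\theta_1$ has variables $q_1,q_2$, the single box of $\theta_2$ has variable $q_3$, and $\theta_0=\theta_3=\emptyset$. The triangle equation gives $k_1=y_2^{-1}$. So $F(p)=x_{-1}(-q_2)x_{-2}(-q_1)\dot s_1x_{-1}(q_3)B$, and
\[p=\Bigl(-\frac1{q_2},\ \frac1{q_1q_2},\ -\frac{1+q_2q_3}{q_1}\Bigr).\]
Hence
\[\rect(S)=\bigl(-S_2,\ -S_1-S_2,\ \max(0,S_2+S_3)-S_1\bigr).\]
Only $S=(0,-1,2)$ rectifies to $T=(1,1,1)$, so $c=1$. Convexity is needed: nothing rectifies to $(0,1,0)$.

\smallskip\noindent\emph{Short roots.}
In rank two, let $P$ correspond to the long simple root $\alpha$, and let $\beta$ be the short one. The triple $\lambda=\mu=\{\alpha\}$, $\nu=\{\alpha,\alpha+\beta\}$ is balanced. It has $\kappa=2$ for the three-dimensional quadric and $\kappa=3$ for the adjoint variety of $G_2$. These are the Chevalley coefficients, so in each case exactly one filling rectifies to $T$.

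\smallskip\noindent\emph{Isotropic Grassmannians.}
For $IG(k,2n)$ with $k<n$, level one consists of the roots $\epsilon_a\pm\epsilon_j$ with $a\le k<j$. Level two consists of the $\epsilon_a+\epsilon_b$ with $a\le b\le k$. Take $k=3$ and
\[\lambda_1=\lambda_2=\lambda_3=\{\epsilon_3\pm\epsilon_j:j>3\}\cup\{2\epsilon_3,\ \epsilon_2+\epsilon_3\}.\]
The images of this shape under the cyclic permutations of $\epsilon_1,\epsilon_2,\epsilon_3$ partition $\Lambda$, so the triple is Levi-movable. All three shapes meet level two, which puts the triple outside the range of \cite{TY,CP}.

\section{Transversality}

Put $\varepsilon=2^{-5N^4}$ and
\[\Omega=\{p\in(\CC^*)^N:|X_k(p)|<\varepsilon\text{ for all }k\}.\]
By Lemma~\ref{lem:Delta}, for $p\in\Omega$ the terms of $\Delta$ other than $\pm p_1\cdots p_N$ have absolute values summing to at most $2^{-3N^4}|p_1\cdots p_N|$. In particular $\Delta\ne0$ on $\Omega$.

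\begin{Lemma}\label{lem:nocurve}
Let $p(s)$ be a polynomial curve in $\CC^N$ of degree at most $N^2$, with $p(0)\in\Omega$. If $\Delta(p(s))$ is constant, then so is $p(s)$.
\end{Lemma}
\begin{proof}
Otherwise, let $s_0$ be a root of $\prod_kp_k(s)$ of least modulus. Factoring $p_k(s)$ into linear factors gives $|p_k(s_0)|\le2^{N^2}|p_k(0)|$. So between $0$ and $s_0$ each term of $\Delta$ grows by a factor of at most $2^{N^4}$. The term $\pm p_1\cdots p_N$ vanishes at $s_0$. Hence
\[|\Delta(p(s_0))|\le2^{-2N^4}|p_1(0)\cdots p_N(0)|<|\Delta(p(0))|,\]
a contradiction.
\end{proof}

\begin{Theorem}\label{thm:transverse}
Let $(F_1,F_2,F_3)=(w_0B,\,B,\,F(p))$ with $p\in\Omega$. For every $P$ and every balanced triple, each point of $\bigcap_iX_{\lambda_i}(F_i)$ lies in the three cells $C_{\lambda_i}(F_i)$, and they meet transversally there.
\end{Theorem}
\begin{proof}
Let $x=gP$ be such a point. Let $\fu_j\subseteq\Ad(g)\fu$ be the span of the $\Ad(g)e_\beta$ with $\beta$ of level at least $j$. This space depends only on $x$, and $[\fu_j,\fu_l]\subseteq\fu_{j+l}$. Let $\fn_i=\fu_1\cap\operatorname{Lie}\operatorname{Stab}(F_i)$. It is the conormal space of the cell for $F_i$ that contains $x$.

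On $C_{\lambda_i}(F_i)$, the dimension of $\fn_i\cap\fu_j$ is the number of boxes of $\lambda_i$ of level at least $j$. On the boundary it can only increase. Since the triple is balanced,
\begin{equation}\label{eq:index}
\sum_i\dim(\fn_i\cap\fu_j)\ge\dim\fu_j\qquad\text{for all }j.
\end{equation}
If $\fn_1+\fn_2+\fn_3$ is a direct sum, then $\dim\fn_i=|\lambda_i|$ for all $i$, and both assertions follow. Suppose it is not direct. We construct a curve that contradicts Lemma~\ref{lem:nocurve}.

Take $j$ maximal such that the sum of the $\fn_i\cap\fu_j$ is not direct. Choose $\xi_i\in\fn_i\cap\fu_j$, not all zero, with $\xi_1+\xi_2+\xi_3=0$. By (\ref{eq:index}) and maximality,
\begin{equation}\label{eq:deep}
\fu_l=\bigoplus_i(\fn_i\cap\fu_l)\qquad\text{for all }l>j.
\end{equation}
We claim that there are $\eta_i(s)=s\xi_i+\sum_{r\ge2}s^r\xi_{i,r}$, with $\xi_{i,r}\in\fn_i\cap\fu_{rj}$, such that
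\begin{equation}\label{eq:loop}
\exp\eta_1(s)\,\exp\eta_2(s)\,\exp\eta_3(s)=1.
\end{equation}
The equation holds modulo $s^2$. Suppose it holds modulo $s^r$, where $r\geq2$. By the Campbell--Hausdorff formula, the coefficient of $s^r$ in the logarithm of the product is $\sum_i\xi_{i,r}$ plus an element of $\fu_{rj}$ determined by the earlier terms. As $rj>j$, we can cancel it by (\ref{eq:deep}). This proves the claim. Since $\fu_l=0$ for $l>N$, the $\eta_i$ are polynomials of degree at most $N$.

Now $\exp\eta_1\in U_-$, $\exp\eta_2\in U_+$, and $\exp\eta_3$ fixes $F_3$. So (\ref{eq:loop}) gives
\[\exp(\eta_2(s))F_3=\exp(-\eta_1(s))F_3 .\]
The left side is $F(p(s))$ for a polynomial curve $p(s)$ with $p(0)=p$. By $H$-homogeneity, $p_k(s)$ has degree at most $\operatorname{ht}\beta_k\le N$ in the coordinates of $\eta_2$, and hence degree at most $N^2$ in $s$. The right side is always opposite to $F_1$. Thus the polynomial $\Delta(p(s))$ has no roots, and is constant.

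By Lemma~\ref{lem:nocurve} the curve is constant. As $U_+$ acts freely on the big cell, $\xi_2=0$. Then $\xi_1=-\xi_3$ is a nilpotent element of two opposite Borel subalgebras, so it vanishes too. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

By Lemma~\ref{lem:movable}, we may assume that $\lambda_i\subseteq\lambda_{i+1}^\vee$ for all $i$.

\subsection{Two volume forms}
Consider the $\ZZ$-scheme
\[\cY=\{(x,p)\in G/P\times\mathbb A^N:\ x\in C_{\lambda_1}(w_0B)\cap C_{\lambda_2}(B)\cap C_{\lambda_3}(F(p))\},\]
with its projection $f:\cY\to\mathbb A^N$. The first two conditions are transverse in every characteristic, because the flags are opposite. They define the open Richardson variety $\mathcal R=B_-w_\lambda P/P\cap Bw_\nu P/P$, which is irreducible of dimension $|\nu/\lambda|$. The third condition is transverse to them, because $F(p)$ ranges over an open subset of $G/B$. So $\cY$ is smooth of relative dimension $N$. It is open in a bundle over $\mathcal R$ with fiber $PF_\mu$, and hence is irreducible. By Kleiman's theorem, the general fiber of $f$ over $\CC$ consists of $c$ reduced points.

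On $\cZ^\circ$, the three flags $g_iF_{\lambda_i}$ are pairwise opposite, by (\ref{eq:triangle}) and (\ref{eq:opposite}). Their cells contain $eP$. The element $\gamma=Y_{w_\lambda w_\nu^{-1}}^{-1}\dot w_\lambda$ carries them to $w_0B$, $B$ and the flag $F(p)$ of (\ref{eq:p}). So we have a map
\[\iota=(\gamma P,\,p):\cZ^\circ\to\cY,\]
and $\Delta(p)$ is a unit on $\cZ^\circ$.

This map is an open immersion. To see it, use the coordinates of Lemma~\ref{lem:solve}(a) with $i=1$. Write $z=w_\lambda w_\nu^{-1}$, so that $w_\nu=z^{-1}w_\lambda$ with lengths adding. The projection $Bw_\nu P/P\cong Bw_\nu B/B\to Bz^{-1}B/B$ sends $\gamma P$ to $Y_z^{-1}B$, which is a Lusztig chart. Thus $y_1\mapsto\gamma P$ is an immersion into $\mathcal R$, and it is open by dimension. For fixed $y_1$, the flag $g_3F_\mu=k_1^{-1}\dot u_0^{-1}y_3^{-1}F_\mu$ parametrizes an open subset of $PF_\mu$. Indeed $\TT_0$ gives a Lusztig chart on $L/B_L^-$, while $(n_1,y_3)$ parametrizes the fiber $U/U_\mu$.

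\begin{Proposition}\label{prop:volume}
If $D=0$ then $c=0$. If $D\ne0$, then $[\CC(q):\CC(p)]=c$ and
\begin{equation}\label{eq:jac}
\det\Bigl(\frac{\partial\log p_k}{\partial\log q_j}\Bigr)=\pm\kappa\,\frac{\Delta(p)}{p_1\cdots p_N}=\pm\kappa\,(1+R(X)).
\end{equation}
\end{Proposition}
\begin{proof}
On $\cY$ there is an exact sequence
\[0\to T\cY\to T\mathbb A^N\oplus T(G/P)\to\mathcal N_1\oplus\mathcal N_2\oplus\mathcal N_3\to0,\]
where $\mathcal N_i$ is the normal space of the $i$th cell. Pull it back to $\cZ^\circ$. Use $\gamma$ to give $T(G/P)$ the basis $\{e_{-\alpha}\}_{\alpha\in\Lambda}$. As coordinates of a tangent vector $v$ in $\mathcal N_i$, use the coefficients of $e_{-\beta}$ in $\Ad(g_i)^{-1}v$ for $\beta\in\lambda_i$. These trivializations are defined over $\ZZ$.

Normalize the invariant form so that $d_\beta=(e_\beta,e_{-\beta})$ is $1$ for long roots and $d$ for short roots. By invariance, the coefficient of $e_{-\beta}$ in $\Ad(g_i)^{-1}e_{-\alpha}$ is $d_\alpha/d_\beta$ times the coefficient of $e_\alpha$ in $\Ad(g_i)e_\beta$. Hence the determinant of $T(G/P)\to\bigoplus\mathcal N_i$ is
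\[\frac{\prod_{\alpha\in\Lambda}d_\alpha}{\prod_i\prod_{\beta\in\lambda_i}d_\beta}\;D=\kappa D .\]
By (\ref{eq:det}), the Jacobian of $f\circ\iota$ is $\kappa D$ times a unit. If $D=0$, then $f$ is not dominant and $c=0$.

Let $D\ne0$. Then $\pi$ and $\iota$ are birational, which gives the degree. The Jacobian of $\pi$ is $D$ times a unit. So the factor $D$ cancels, and Lemma~\ref{lem:solve}(b) gives
\[\frac{dp_1\wedge\dots\wedge dp_N}{\Delta}=\pm\kappa\,q^m\bigwedge_jd\log q_j\]
for some monomial $q^m$. By Lemma~\ref{lem:Delta}(c), $\pm\kappa q^m=\det(\partial\log A_k/\partial\log q_j)$. Each entry of this matrix has $\deg_S\le0$ for every $S\in\RR^N$. Therefore $m=0$.
\end{proof}

If $D=0$, no filling rectifies, by Lemma~\ref{lem:solve}(d), and the formula of the Main Theorem holds. Assume from now on that $D\ne0$.

\subsection{Extensions of a degree function}
Let $T$ be convex. Then $-\deg_T$ is a real valuation of $\CC(p)$. We count the extensions of $\deg_T$ to $\CC(q)$ in two ways.

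\begin{Lemma}\label{lem:indep}
The number of extensions does not depend on the convex filling $T$.
\end{Lemma}
\begin{proof}
The family of intersections of the closed Schubert varieties is proper over $\CC^N$. So by Theorem~\ref{thm:transverse}, $f$ is a covering of degree $c$ over $\Omega$. In the coordinates $(z,X)$, the set $\Omega$ is the product of the adjoint torus and a punctured polydisc. The covering is equivariant for the torus. It therefore splits into $c$ equivariant sections after the substitution $X_k=Z_k^m$, where $m=c!$. Let $\Gamma$ be the group that multiplies the $Z_k$ by $m$th roots of unity.

The field $\CC(q)=\CC(\cY)$ is generated over $\CC(z)$ by $H$-invariant functions. Along a section, each of these is meromorphic on the punctured polydisc and algebraic over $\CC(Z)$. After multiplication by a polynomial it is integral over $\CC[Z]$, hence bounded, hence holomorphic. So the sections give all $c$ of the $\CC(p)$-embeddings of $\CC(q)$ into
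\[\FF=\operatorname{Frac}\bigl(\CC\{Z\}[z^{\pm1}]\bigr),\]
where $\CC\{Z\}$ is the ring of convergent power series.

Since $\deg_TX_k<0$, the function $\deg_T$ extends termwise to $\FF$. This extension is $\Gamma$-invariant, and $\CC(p)$ is dense in $\FF^\Gamma$. Thus the completion of $\FF$ is Galois over the completion of $\CC(p)$, with group $\Gamma$. Extensions of a real valuation to a finite field extension correspond to conjugacy classes of embeddings over the completion \cite[II.8]{Ne}. So the extensions of $\deg_T$ to $\CC(q)$ correspond to the $\Gamma$-orbits on our $c$ embeddings. These orbits do not involve $T$.
\end{proof}

\begin{Lemma}\label{lem:monomial}
The extensions of $\deg_T$ to $\CC(q)$ are exactly the functions $\deg_S$ with $\rect(S)=T$.
\end{Lemma}
\begin{proof}
In either $(\FF,\deg_T)$ or $(\CC(q),\deg_S)$, a nonzero element $\varphi$ has an initial form $\init\varphi$, which is a homogeneous rational function. Let $\vartheta_k$ be $p_k\,\partial/\partial p_k$ in the first field and $q_k\,\partial/\partial q_k$ in the second. Then $\vartheta_k\varphi/\varphi$ has degree at most $0$, and its degree $0$ part is $\vartheta_k(\init\varphi)/\init\varphi$.

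Consequently, if $\det(\vartheta_k\varphi_j/\varphi_j)$ has degree $0$ for some $\varphi_1,\dots,\varphi_N$, then the $\init\varphi_j$ are algebraically independent. In that case, the degree of any Laurent polynomial in the $\varphi_j$ is the largest degree of one of its terms.

Every extension of $\deg_T$ comes from an embedding in $\FF$. There, the determinant (\ref{eq:jac}) and its inverse have degree $0$. Taking $\varphi_j=q_j$ shows that the extension is $\deg_S$, with $S_j$ the degree of $q_j$. Then $\rect(S)=T$.

Conversely, let $\rect(S)=T$. Then every $\deg_SX_k<0$, so (\ref{eq:jac}) has degree $0$. Taking $\varphi_k=p_k$ shows that $\deg_S$ restricts to $\deg_T$.
\end{proof}

\subsection{Conclusion of the proof; the dual case}
By Lemmas~\ref{lem:indep} and~\ref{lem:monomial}, the number of $S$ rectifying to $T$ is the same for all convex $T$. Choose $T$ with entries linearly independent over $\QQ$.

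If $\rect(S)=T$, the entries of $S$ are also independent. So each $\init p_k$ is a scalar times a monomial $q^{M_k}$, and $T=MS$ for the integer matrix $M$ with rows $M_k$. The degree $0$ part of (\ref{eq:jac}) says that $\det M=\pm\kappa$. Thus $\deg_S$ has ramification index $\kappa$ over $\deg_T$. Both residue fields are $\CC$. In residue characteristic $0$ there is no defect, so the degree of a finite extension is the sum of the products of ramification indices and residue degrees \cite[Section~3.3]{EP}. Hence
\[c=[\CC(q):\CC(p)]=\kappa\cdot\#\{S:\rect(S)=T\}.\]

The same computation shows that every linear piece of $\rect$ whose image meets the convex fillings has determinant $\pm\kappa$. This proves the integrality assertion made after the Main Theorem.

Finally, identify the rational cohomology rings of $G/B$ and its Langlands dual through the invariant form, so that $\alpha^\vee=d_\alpha\alpha$. The dual divided difference operators are $\partial_i/d_{\alpha_i}$. Therefore the dual Schubert class indexed by $w_\lambda$ is $d^{\,\short(\lambda)}\sigma_\lambda$, and the dual intersection number is $c/\kappa$.\qed

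\section{Polynomial-time verification}

We prove Theorem~\ref{thm:sharpP}. For an unbalanced triple the verifier accepts nothing. The exceptional types involve finitely many numbers. So we may take $G$ to be a classical matrix group of rank $n$, and the triple to be balanced.

Call a quantity {\bf moderate} if it is bounded by $2^{n^{O(1)}}$, with absolute implied constants. A group element is moderate if it and its inverse have moderate entries. The witnesses will locate the intersection points for one explicit triple of flags. The openness of $\Omega$ keeps these points well conditioned.

\subsection{Counting well-conditioned zeros}

\begin{Lemma}\label{lem:count}
Let $\Psi:\CC^m\to\CC^m$ be a polynomial map with moderate integer coefficients, whose dimension and degree are $n^{O(1)}$, and which can be evaluated in polynomial time. Suppose that $|t|$ and $1/|\det d\Psi(t)|$ are at most a given moderate $M$ at every zero $t$. Then counting the zeros of $\Psi$ is in $\#\mathrm P$.
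\end{Lemma}
\begin{proof}
Call $t$ good if $|t|\le M+1$ and $|\det d\Psi(t)|\ge1/(2M)$. Some moderate $M'$ bounds $\|d\Psi(t)^{-1}\|$ at good points, and bounds the first two derivatives of $\Psi$ for $|t|\le M+2$. Let $\Psi_\eta$ be the piecewise-linear interpolation of $\Psi$ on the standard triangulation of the cubical grid $(\eta\ZZ)^{2m}$.

Choose a radius $r$, and then a much smaller mesh $\eta$, with $1/r$ and $1/\eta$ moderate. We can arrange that on the $r$-ball about a good point $t$, the derivatives of $\Psi$ and $\Psi_\eta$ are within $1/(2M')$ of $d\Psi(t)$. On this ball, each of the two maps then shrinks distances by a factor of at most $2M'$. By the contraction principle, each also covers the ball of radius $r/(2M')$ about its value at $t$.

Now $|\Psi-\Psi_\eta|$ is at most $\eta$ times a moderate number. So a good zero of either map has exactly one zero of the other within distance $r$, and the distance between them is at most $\eta$ times a moderate number. Zeros of $\Psi$ are good with room to spare. Hence they are in bijection with the good zeros of $\Psi_\eta$.

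The witness for a good zero of $\Psi_\eta$ is the unique simplex containing it in its relative interior. The verifier checks by rational linear algebra that this simplex has exactly one zero in its relative interior, and that this zero is good.
\end{proof}

We also need an elementary estimate. Suppose an integer polynomial $J$ of degree $e$ has no zero in the ball of radius $r$ about $t\in\CC^m$. Factoring $J$ on lines through $t$ gives $|J(t')|\le|J(t)|(1+|t'-t|/r)^e$ for all $t'$. Since $|J|\ge1$ somewhere on the unit torus,
\begin{equation}\label{eq:lower}
|J(t)|\ge\bigl(1+(|t|+\sqrt m)/r\bigr)^{-e}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:sharpP}}
Let $T$ be the basic filling, put $p_k=2^{5N^4T_k}$, and take the flags $F_i$ of Theorem~\ref{thm:transverse}. Then $|X_k|\le\varepsilon^2$. By Gaussian decomposition near the identity, there is a $\delta>0$, with $1/\delta$ moderate, such that whenever $\|a_i-1\|\le\delta$, the triple $(a_iF_i)$ is a $G$-translate of one given by a point of $\Omega$. Thus
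\begin{equation}\label{eq:robust}
\text{the conclusion of Theorem~\ref{thm:transverse} holds for all such triples }(a_iF_i).
\end{equation}

Write $F_i=h_iB$ with $h_i$ moderate and integral, and put $w_i=w_{\lambda_i^\vee}$. Then $C_{\lambda_i}(F_i)$ is parametrized by
\[m_iP,\qquad m_i=h_i\exp(t_i)\dot w_i,\qquad t_i\in\operatorname{Lie}(U_+\cap w_iU_-w_i^{-1}).\]
Put $h=h_2\dot w_2$, and factor $h^{-1}m_i=v_ib_i$, with $v_i$ in the unipotent group opposite to $U$ and $b_i\in P$. For $i=2$ this is always possible, with $b_2=1$. For $i=1,3$ it is possible exactly when a product $E(t)$ of minors is nonzero, where $t=(t_1,t_2,t_3)\in\CC^{2|\Lambda|}$. Define
\[\psi(t)=\bigl(\log(v_2v_1^{-1}),\ \log(v_2v_3^{-1})\bigr)\in\CC^{2|\Lambda|}.\]
The fiber of $\psi$ through $t$ is the intersection of the cells for the flags $a_iF_i$, where $a_i=hv_2v_i^{-1}h^{-1}$. In particular $\psi$ has exactly $c$ zeros on $\{E\neq0\}$. Let $t$ be one of them, giving the point $x\in G/P$.

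\emph{The point $t$ is moderate.} Along a reduced word for $w_i$, write $x=h_i\tau_1\cdots\tau_\ell P$, where each $\tau_l$ is $x_j(a)\dot s_j$ or $x_{-j}(a)$, with $|a|\le1$. Replacing a factor $x_{-j}(a)$ by $1$ gives a point of the boundary of $X_{\lambda_i}(F_i)$. A moderate conjugate of $x_{-j}(a)$ carries that point to $x$. By (\ref{eq:robust}), this conjugate is not within $\delta$ of $1$. So $1/a$ is moderate for every such factor.

Now $\tau_1\cdots\tau_\ell=\exp(t_i)\dot w_ib$ with $b\in B$. The diagonal part of $b$ is a product of Weyl group conjugates of the elements $\alpha_j^\vee(a)$, so it is moderate. Its entries are the pivots in the Gaussian decomposition of $\dot w_i^{-1}\tau_1\cdots\tau_\ell$. Cramer's rule shows that $\exp(t_i)$, and hence $t_i$, is moderate.

\emph{The number $1/E(t)$ is moderate.} At a zero, $b_i=m_2^{-1}m_i$ is moderate, and $E(t)$ is a product of determinants of diagonal blocks of $b_1$ and $b_3$.

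\emph{The number $1/\det d\psi(t)$ is moderate.} By the last two steps, there is a radius $r$, with $1/r$ moderate, such that $E\ne0$ and $\|a_i-1\|\le\delta$ on the $r$-ball about $t$. By (\ref{eq:robust}), $d\psi$ is invertible on this ball. Multiplying $\det d\psi$ by a power $E^{n^{O(1)}}$ and a moderate integer gives an integer polynomial of degree $n^{O(1)}$. Apply (\ref{eq:lower}) to it.

Finally, add a variable $s$ and put $\Psi(t,s)=(E^e\psi,\ sE-1)$, where $e=n^{O(1)}$ clears the denominators. After scaling by a moderate integer, $\Psi$ satisfies the hypotheses of Lemma~\ref{lem:count}, and it has $c$ zeros.\qed

\section{Final remarks and questions}\label{sec:final}

Suppose a triple is Levi-movable and $\kappa=1$, as happens in all simply-laced types. Then there are real flags for which all $c$ intersection points are real. Indeed, for $T$ with independent entries, the $c$ functions $\deg_S$ on $\RR(q)$ have ramification index and residue degree $1$ over $\RR(p)$. They give $c$ solutions over the real closed field of real Hahn series, and Tarski's principle applies. For Grassmannians this reality statement is due to Vakil \cite{Va}.

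\begin{Problem}
Find a root system uniform rule, verifiable in polynomial time, for unbalanced triples.
\end{Problem}

This is the statement one would most like, and our method does not reach it. If $c\ne0$ and the triple is unbalanced, then (\ref{eq:index}) fails for some $j$ at points of the three cells. The triangle equation can then no longer be solved level by level, and the curve (\ref{eq:loop}) may be obstructed. A single weight $\kappa$ should not be expected either: \cite[Remark~5.26]{HY} gives a type $A$ triple whose ramification indices are $1,1,1$ for one valuation and $1,2$ for another.

\begin{Problem}
Describe $\rect$ by local moves.
\end{Problem}

We compute it from rational functions, and the witnesses of Section~6 are not the skew fillings themselves. In the cominuscule case, the Main Theorem and \cite{TY} show that our fillings are equinumerous with the standard tableaux of shape $\nu/\lambda$ having a fixed rectification. A local description should give a bijection, and with it a jeu de taquin for boxes of every level.

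\end{document}
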